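# Orbits and the stratification of finite supergroup schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any finite supergroup scheme over a field of odd characteristic. We classify the localizing and thick tensor ideals of its stable module category, and more generally of the equivariant category of any affine $G$-superscheme of finite type. We show that projectivity and nilpotence are detected on elementary subgroups, and we extend the Suslin–Friedlander–Bendel description of support varieties to all infinitesimal supergroup schemes. The proofs decompose the problem along orbits and reduce it to ordinary group schemes.

## Introduction

Bovdi and Zubkov [BZ] proved that the orbits of an algebraic supergroup are locally closed, and that the even part decides which of them are closed. We ask how far orbits and purely even data determine the cohomology of an action and its category of equivariant sheaves. For finite groups this is the subject of Quillen's stratification theorem [Q]. For finite supergroup schemes it has been open even for the action on a point.

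### Notation

Throughout, $k$ is a field of characteristic $p\ge3$. Modules are supermodules, morphisms are even, and $\Pi$ is the parity shift.

Let $G$ be a finite supergroup scheme with group algebra $kG$, largest even subgroup $G_0$, and $V=\operatorname{Lie}(G)_{\bar1}\subset kG$. For $x\in V$ we have $x^2=\frac12[x,x]\in\operatorname{Lie}G_0$.

Let $G$ act on an affine superscheme $X=\operatorname{Spec}A$ of finite type. Put
$$H(G,A)=\bigoplus_n H^n(G,A)_{\bar n},\qquad |G;X|=\operatorname{Spec}H(G,A).$$
This graded ring is commutative, and the omitted homogeneous classes have square zero. We write $\operatorname{Spec}^h$ for the space of homogeneous primes. A point $\theta$ with values in a field determines the homogeneous prime $\mathfrak p_\theta$ generated by the homogeneous elements of $\ker\theta$.

Let $\operatorname{Perf}_G(X)$ be the bounded derived category of equivariant vector bundles, and let $\mathcal T(G,X)$ be its Ind-completion. When $X$ is a point we write $H(G)$, $|G|$ and $\mathcal T(G)$. Thus $\mathcal T(G)=K(\operatorname{Inj}kG)$, and $\operatorname{StMod}kG$ is its part supported on $\operatorname{Proj}H(G)$.

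### Results

**Theorem A (stratification).** The algebra $H(G,A)$ is finitely generated and stratifies $\mathcal T(G,X)$. Consequently:

1. Support gives a bijection between the localizing tensor ideals of $\mathcal T(G,X)$ and the subsets of $\operatorname{Spec}^hH(G,A)$.
2. Thick tensor ideals of $\operatorname{Perf}_G(X)$ correspond to specialization closed subsets, and its Balmer spectrum is $\operatorname{Spec}^hH(G,A)$.
3. $\operatorname{supp}(M\otimes M')=\operatorname{supp}M\cap\operatorname{supp}M'$ for all objects $M,M'$.

In particular, for every finite supergroup scheme, the localizing tensor ideals of $\operatorname{StMod}kG$ correspond to the subsets of $\operatorname{Proj}H(G)$.

For $x\in V$, let $S_x\le G_0$ be the scheme-theoretic stabilizer. Define a supergroup scheme $G_x^-$ and an *ordinary* finite group scheme $G_x^+$ by
$$kG_x^-=kS_x[v]/(v^2-x^2),\qquad kG_x^+=kS_x[y]/(y^p-x^2),$$
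where $v$ is odd, $y$ is even, and both are primitive. Sending $v$ to $x$ gives a homomorphism $G_x^-\to G$. The quotients $G_x^-\to\mathbb G_a^-$ and $G_x^+\to\mathbb G_{a(1)}$ give classes $\zeta\in H^1(G_x^-,k)$ and $\chi\in H^2(G_x^+,k)$, normalized in §3 and §5.

**Theorem B (orbit decomposition).** Let $k$ be algebraically closed. Restriction gives bijections
$$|G;X|(k)=\coprod_{q\in X(k)/G(k)}|G_q|(k),\qquad |G|(k)=\coprod_{x\in V/G(k)}\{\theta\in|G_x^-|(k):\theta(\zeta)=1\},$$
where $G_q$ is the stabilizer of $q$. The set indexed by $x$ is canonically identified with $\{\theta\in|G_x^+|(k):\theta(\chi)=1\}$.

Following [DK2], let
$$\mathbb P_r=k[u_0,\dots,u_{r-1},v]/(u_0^p,\dots,u_{r-2}^p,\ u_{r-1}^p+v^2).$$
Here $v$ is odd and primitive, and $\Delta(u_i)$ is given by the same formula as in $k\mathbb G_{a(r)}=\mathbb P_r/(v)$. In particular, $\Delta(u_i)-u_i\otimes1-1\otimes u_i$ involves only $u_0,\dots,u_{i-1}$.

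Call a finite supergroup scheme *elementary* if its group algebra is a Hopf quotient of some $\mathbb P_r\otimes k(\mathbb Z/p)^s$. It need not be unipotent. The quotients of $\mathbb P_r$ give the multiparameter supergroups of [DK2].

**Theorem C (detection).** A $kG$-module $M$ is projective if and only if $M_K|_E$ is projective for every field extension $K/k$ and every elementary $E\le G_K$. If $U$ is a unital associative $G$-superalgebra, a homogeneous class in $H^*(G,U)$ is nilpotent if and only if all its restrictions to such $E$ are nilpotent.

Let $V_r(G)$ be the scheme of Hopf superalgebra maps $\phi:\mathbb P_r\to kG$. Let $\phi_1$ be the restriction of $\phi$ to the subalgebra $\mathbb P_1=k[u,v]/(u^p+v^2)$, where $u=u_{r-1}$. One has $H(\mathbb P_1)=k[\zeta]$. Pulling back along $\phi_1$ and setting $\zeta=1$ defines the Drupieski–Kujawa morphism $\Psi:V_r(G)\to|G|$.

**Theorem D (rank varieties).** Let $G$ be infinitesimal of height $\le r$. Then $\Psi$ is a universal homeomorphism. For a finite-dimensional module $M$ and a geometric point $\phi$, the prime $\mathfrak p_{\Psi(\phi)}$ lies in $\operatorname{supp}M$ if and only if $\phi_1^*M$ has infinite projective dimension.

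In particular, the cohomological spectrum of every finite-dimensional restricted Lie superalgebra $\mathfrak g$ is homeomorphic to
$$\{(u,x)\in\mathfrak g_{\bar0}\times\mathfrak g_{\bar1}:\ [u,x]=0,\ \ u^{[p]}+\tfrac12[x,x]=0\}.$$

### Previous work and what is new

Stratification is due to Benson, Iyengar and Krause [BIK4] for finite groups, and to those authors with Pevtsova [BIKP1] for finite group schemes. The Balmer spectrum for actions on ordinary affine schemes is computed in [L1] for finite groups and in [L2] for finite flat groupoids.

For supergroups, Drupieski [D] proved finite generation of cohomology. Detection [BIKP2], stratification of the stable category [BIKP3] and rank varieties [DK2] were established for **unipotent** supergroup schemes. For Frobenius kernels of $GL(m|n)$, the spectrum was determined up to a finite morphism [DK1].

The non-unipotent problem is posed in [DK2, §1.2]; see also [BIKP3]. The obstacle identified in [DK2] is that the classical reduction to a Borel subgroup uses Kempf vanishing, which does not carry over to supergroups. Theorems A, C and D remove the unipotence hypothesis. To my knowledge Theorem B and the extension to actions on superschemes are also new.

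The proof has two main steps. First, the de Rham complex of $G/G_0$ lets us localize over the $G_0$-orbits in $V$, which reduces the problem to subgroups with one odd dimension. Second, a hypersurface Hopf superalgebra exchanges the odd square root $v$ of $x^2$ for an even $p$-th root $y$. The results on unipotent supergroups are not used.

### Results used

We use Harish-Chandra pairs ([M]; [BZ, §4]), the theorem that $G/G_q\to X$ is an immersion [BZ, Theorem 9.5], and the following results. In (K2)–(K4), $L$ is an ordinary finite group scheme.

**(K1)** [D] The algebra $H(G)$ is finitely generated, and $H^*(G,M)$ is finite over it when $\dim M<\infty$.

**(K2)** [BIKP1] The stable category of ungraded $kL$-modules is stratified by $H(L)$.

**(K3)** [S, FP] Every homogeneous prime of $H(L)$ is the image of a homogeneous prime of $H(E)$, for some extension $K/k$ and some subgroup $E\cong\mathbb G_{a(r)}\times(\mathbb Z/p)^s$ of $L_K$.

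**(K4)** [SFB] Let $k$ be algebraically closed and $L$ infinitesimal of height $\le r$. Given $\psi:\mathbb G_{a(r)}\to L$, pull back cohomology along $k[u]/(u^p)\to kL$, $u\mapsto\psi(u_{r-1})$, and set a fixed degree two generator equal to $1$. This is a bijection $\operatorname{Hom}(\mathbb G_{a(r)},L)\to|L|(k)$. The point given by $\psi$ lies in the support of a finite-dimensional module exactly when that module is not free over $k[u]/(u^p)$.

## 1. Support and descent

Our tensor triangulated categories are Ind-completions of rigid symmetric monoidal stable $\infty$-categories. In each of them $\operatorname{End}^*(\mathbf 1)$ is finite over its even-degree part, which is noetherian. Supports are taken over that ring, which has the same homogeneous spectrum as the corresponding ring $H$.

Write $\langle M\rangle$ for the localizing tensor ideal generated by $M$. A coproduct-preserving tensor functor $f^*:\mathcal T\to\mathcal T'$ has a coproduct-preserving right adjoint $f_*$, and $f_*(f^*M\otimes M')\cong M\otimes f_*M'$. It induces a map $\varphi$ of homogeneous spectra.

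We use the following properties of the local cohomology functors $\Gamma_{\mathfrak p}$ and of $\operatorname{supp}M=\{\mathfrak p:\Gamma_{\mathfrak p}M\neq0\}$; see [BIK1], [BIK2] and [BIK3, §7].

- **(S1)** $\Gamma_{\mathfrak p}M\cong\Gamma_{\mathfrak p}\mathbf 1\otimes M$, the object $\Gamma_{\mathfrak p}\mathbf 1$ is nonzero, and the objects $\Gamma_{\mathfrak p}M$ generate $\langle M\rangle$.
- **(S2)** For a finite sequence $\mathbf b$ of homogeneous elements of even degree, the Koszul object $\mathbf 1/\!\!/\mathbf b$ is supported on the primes containing $\mathbf b$. For each such prime, $\Gamma_{\mathfrak p}\mathbf 1\in\langle\mathbf 1/\!\!/\mathbf b\rangle$.
- **(S3)** $\Gamma_{\mathfrak q}f^*\Gamma_{\mathfrak p}\mathbf 1$ is $\Gamma_{\mathfrak q}\mathbf 1$ if $\varphi(\mathfrak q)=\mathfrak p$, and is zero otherwise.

Say that $\mathcal T$ is *minimal at* $\mathfrak p$ if $\Gamma_{\mathfrak p}M\ne0$ implies $\Gamma_{\mathfrak p}\mathbf 1\in\langle M\rangle$. It is *stratified* if this holds for all $\mathfrak p$. In that case (S1) and (S3) give
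$$\operatorname{supp}f^*M=\varphi^{-1}(\operatorname{supp}M).\tag{1}$$

**Lemma 1.** Let $W=\mathbf 1/\!\!/\mathbf b\in\mathcal T'$, with $\mathbf b$ possibly empty. Let $\Omega$ be the set of primes over $\mathfrak p$ that contain $\mathbf b$. Suppose $\Gamma_{\mathfrak p}\mathbf 1\in\langle f_*W\rangle$.

(a) The set $\Omega$ is nonempty.

(b) Suppose also that $\mathcal T'$ is minimal at the points of $\Omega$, and that any point of $\Omega$ is carried to any other by a tensor autoequivalence $\sigma$ with $\sigma f^*\cong f^*$. Then $\mathcal T$ is minimal at $\mathfrak p$.

*Proof.* Let $0\ne M=\Gamma_{\mathfrak p}M$. Then $M\in\langle M\otimes f_*W\rangle$, so $f^*M\otimes W\ne0$. Hence $\operatorname{supp}f^*M$ meets $\Omega$. Taking $M=\Gamma_{\mathfrak p}\mathbf 1$ proves (a).

In (b), the support of $f^*M$ is invariant under each $\sigma$, so it contains $\Omega$. The object $f^*\Gamma_{\mathfrak p}\mathbf 1\otimes W$ is supported in $\Omega$, so it lies in $\langle f^*M\rangle$ by minimality. Applying $f_*$ gives $\Gamma_{\mathfrak p}\mathbf 1\otimes f_*W\in\langle M\rangle$. Therefore $\Gamma_{\mathfrak p}\mathbf 1\in\langle M\rangle$. ∎

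**Lemma 2.** Suppose $\mathcal T=\mathcal T^0\times\mathcal T^1$, where $\mathcal T^0$ is a tensor subcategory containing $\mathbf 1$ and $\mathcal T^0\otimes\mathcal T^1\subset\mathcal T^1$. Then $\mathcal T$ is stratified if and only if $\mathcal T^0$ is.

*Proof.* For $M\in\mathcal T^0$, the $\mathcal T^0$-component of $\langle M\rangle$ is the ideal that $M$ generates in $\mathcal T^0$. This gives "only if".

Conversely, let $0\neq M=\Gamma_{\mathfrak p}M$ and choose a compact $P$ with $\operatorname{Hom}(P,M)\ne0$. The $\mathcal T^0$-component of $P^\vee\otimes M$ is nonzero, so it generates $\Gamma_{\mathfrak p}\mathbf 1$. ∎

It follows that $\mathcal T(L)$ is stratified for every ordinary finite group scheme $L$. Indeed, Lemma 2 reduces us to purely even modules, and (K2) handles the nonmaximal primes. The objects supported at the maximal ideal form $\langle kL\rangle\simeq D(kL)$. There, tensoring a nonzero object with $kL$ gives a nonzero sum of shifts of $kL$.

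## 2. Finiteness and field extension

**Lemma 3.** The algebra $B=(A^G)_{\bar0}$ is finitely generated, and $A$ is finite over $B$. If $k=\bar k$, the maximal ideals of $B$ correspond to the $G(k)$-orbits in $X(k)$. For every finitely generated equivariant $A$-module $M$, the module $H^*(G,M)$ is finite over $H(G)\otimes B$.

*Proof.* We may assume $k=\bar k$. The identity component of $G$ has nilpotent augmentation ideal. Hence for large $n$ it fixes the subalgebra $A'=\{a^{p^n}:a\in A_{\bar0}\}$. So $B$ contains $(A')^{G(k)}$, and the assertions about $B$ follow from the invariant theory of finite groups.

Filter $M$ by the powers of the radical of $kG$. Each layer is a finite sum of modules $P\otimes M'$, with $P$ a simple $G$-module and $M'$ a finite $B$-module. Since $H^*(G,P\otimes M')=H^*(G,P)\otimes M'$, the last assertion follows from (K1). ∎

In particular $H=H(G,A)$ is finitely generated, and graded morphisms between perfect complexes form finite $H$-modules.

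Let $\kappa(\mathfrak p)$ be the degree zero part of the graded residue field of a homogeneous prime $\mathfrak p$. Call $\mathfrak p$ *rational* if $\kappa(\mathfrak p)=k$. The next lemma adapts the generic point argument of [BIKP1].

**Lemma 4.** If $\mathcal T(G_K,X_K)$ is minimal at all rational primes, for every algebraically closed $K/k$, then $\mathcal T(G,X)$ is stratified.

*Proof.* Given $\mathfrak p$, choose $a_0\notin\mathfrak p$ and $a_1,\dots,a_d$, all of the same even degree, such that the $a_i/a_0$ form a transcendence basis of $\kappa(\mathfrak p)$. Let $K$ be an algebraic closure of $k(\mathbf t)=k(t_1,\dots,t_d)$, and let $f^*$ be extension of scalars. Put $b_i=a_i-t_ia_0$ and $W=\mathbf 1/\!\!/\mathbf b$. The map $t_i\mapsto a_i/a_0$ makes the homogeneous localization $H_{\mathfrak p}$ a $k(\mathbf t)$-algebra.

For a compact $P$, put $Y=\operatorname{Hom}^*(P,\mathbf 1)_{\mathfrak p}$. The sequence $\mathbf b$ is weakly regular on $Y[\mathbf t]$, with quotient $Y$. Since $K$ is flat over $k[\mathbf t]$, the sequence is weakly regular on $Y\otimes_kK$. Thus
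$$\operatorname{Hom}^*(P,f_*W)_{\mathfrak p}=(Y\otimes_kK)/(\mathbf b)=Y\otimes_{k(\mathbf t)}K.$$
A $k(\mathbf t)$-basis of $K$ therefore gives an isomorphism $\bigoplus\mathbf 1_{\mathfrak p}\to(f_*W)_{\mathfrak p}$. Hence $\Gamma_{\mathfrak p}\mathbf 1\in\langle f_*W\rangle$.

The set $\Omega$ of Lemma 1 is the spectrum of $\kappa(\mathfrak p)\otimes_{k(\mathbf t)}K$. Its points are rational over $K$, and $\operatorname{Aut}(K/k(\mathbf t))$ permutes them transitively. Apply Lemma 1. ∎

## 3. The de Rham complex of $G/G_0$

Let $R=\operatorname{Sym}(V^*)$ be the ordinary polynomial ring on $V$. Choose a basis $x_i$ of $V$ with dual basis $\xi_i$, and a basis $e_j$ of $\operatorname{Lie}G_0$. Write $x^2=\sum_jc_j(x)e_j$, with $c_j\in R_2$.

Call a finitely generated graded $G_0$-equivariant $R$-module *uncurved* if $\omega=\sum_jc_je_j$ acts on it as zero. The module $R$ is uncurved. Indeed, $\omega$ is a derivation of $R$, and it sends $\xi\in V^*$ to the polynomial $-\xi([x^2,x])$, which vanishes identically. Finite sums, shifts and subquotients of uncurved modules are uncurved.

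Give $M_n$ cohomological degree $n$ and parity $\bar n$, and use the sign rule for both gradings. Then $R$ is graded commutative. Let $kG$ act on $\mathcal O(G)$ by right translation, and for uncurved $M$ set
$$F(M)=(M\otimes\mathcal O(G))^{G_0}=\operatorname{Ind}_{G_0}^GM,\qquad d=\sum_i\xi_i\otimes x_i.$$

The operator $d$ commutes with $G_0$ and with left translations. Its square is $-\sum_j c_j\otimes e_j$. On $G_0$-invariants $1\otimes e_j$ acts as $-e_j\otimes1$, so $d^2=\omega\otimes1=0$ on $F(M)$.

Induction is exact for finite supergroup schemes. So $F$ is an exact functor to bounded-below complexes of $G$-modules. The $x_i$ act by derivations, so $F$ takes quotient algebras of $R$ to commutative differential graded (dg) $G$-algebras, and modules over them to dg modules. The dg algebra $F_G(R)=F(R)$ is contravariantly functorial in $G$, by pullback of functions.

**Lemma 5.** The complex $F(M)$ has finite-dimensional total cohomology, and $k\to F(R)$ is a quasi-isomorphism.

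*Proof.* Let $J\subset\mathcal O(G)$ be the ideal generated by the odd elements. The associated graded algebra of the $J$-adic filtration is $\bigwedge V^*\otimes\mathcal O(G_0)$. It is the coordinate ring of the semidirect product $\operatorname{gr}G=V\rtimes G_0$ [BZ, §6]. In particular each $J^m/J^{m+1}$ is an injective $G_0$-module.

Since $x_iJ^m\subset J^{m-1}$, the spaces $\bigoplus_n(M_n\otimes J^{m-n})^{G_0}$ form a filtration of $F(M)$ by subcomplexes. It is finite in each degree. The associated graded complex is $M\otimes\bigwedge V^*$ with the Koszul differential $\sum\xi_i\otimes\partial_i$. Its homology is $\operatorname{Tor}^R(M,k)$, which is finite-dimensional. For $M=R$ it is $k$ in degree zero, represented by $1$. ∎

Each $b\in R^{G_0}$ gives an invariant cocycle $b\otimes1$ in $F(R)$. We obtain a graded homomorphism
$$R^{G_0}\longrightarrow H(G),\tag{2}$$
natural in $G$. The class of $b$ acts on $F(M)$ as multiplication by $b$.

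For $G=\mathbb G_a^-$, with group algebra $k[v]/(v^2)$, the complex $F(R)$ is an injective resolution of $k$ and (2) is an isomorphism. We let $\zeta$ be the class of the coordinate dual to $v$.

## 4. Restriction to an orbit

In this section $k=\bar k$, $H=H(G,A)$ and $\mathcal T=\mathcal T(G,X)$. We treat two settings together.

**Setting I.** Put $C=A$ and $B=(A^G)_{\bar0}$. Let $\mathcal A$ be the category of finitely generated equivariant $A$-modules, and put $F(M)=M$.

**Setting II.** Here $X$ is a point. Put $C=R$ and $B=R^{G_0}$. Let $\mathcal A$ be the category of uncurved modules, with $F$ as in §3.

In both settings $B$ maps to $H$, and $H^*(G,F(M))$ is a finite $H$-module for $M\in\mathcal A$. This follows from Lemma 3, or from Lemma 5 and (K1).

The category $\operatorname{Perf}_G(X)$ is the full subcategory of $D(A\#kG)$ consisting of the complexes that are perfect over $A$. Hence $\operatorname{RHom}(-,F(M))$ defines an object $[M]\in\mathcal T$. The assignment $M\mapsto[M]$ extends to an exact functor on bounded complexes over $\mathcal A$, and $[C]=\mathbf 1$.

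If an invariant ideal $I$ kills $M$, then
$$[M]\in\langle[C/I]\rangle.\tag{3}$$
In Setting II this holds because the dg module $F(M)$ is a retract of $F(R/I)\otimes F(M)$. In Setting I, let $i:\operatorname{Spec}A/I\to X$ be the inclusion. By adjunction, $[A/I]=i_*\mathbf 1$ and $[M]=i_*M'$ for some $M'$. The object $i_*M'$ is a retract of $i_*i^*i_*M'=i_*\mathbf 1\otimes i_*M'$.

The next lemma is in the spirit of the fibrewise arguments of [Q, L1, L2].

**Lemma 6.** Let $b_1,\dots,b_s\in B$ be homogeneous of even degree. Let $I\subset C$ be an invariant homogeneous ideal that contains them and is nilpotent modulo $(b_1,\dots,b_s)$.

(a) If a homogeneous prime $\mathfrak p$ of $H$ contains the $b_i$, then $\Gamma_{\mathfrak p}\mathbf 1\in\langle[C/I]\rangle$.

(b) Every homogeneous element of $H(G,F(C/I))$ has a $p^e$-th power in the image of $H$, for some $e$.

*Proof.* (a) The object $\mathbf 1/\!\!/\mathbf b$ is the image of the Koszul complex of $\mathbf b$ on $C$. The homology modules of this complex lie in $\mathcal A$ and are killed by a power of $I$. Filtering them by powers of $I$ and using (3) gives $\mathbf 1/\!\!/\mathbf b\in\langle[C/I]\rangle$. Now apply (S2).

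(b) Write $h(M)=H^*(G,F(M))$. The map $C\to C/I$ is a composite of quotients by square-zero invariant ideals and quotients by one of the $b_i$. It suffices to treat each kind of quotient of an intermediate algebra $C'$. Let $c$ be a homogeneous class on the quotient whose degree and parity agree.

If $J\subset C'$ has square zero, the connecting map $\delta:h(C'/J)\to h(J)$ is a derivation. Hence $\delta(c^p)=p\,\delta(c)c^{p-1}=0$, so $c^p$ lifts.

Now consider $C'\to C'/bC'$. Choose $m\ge1$ such that $b$ is injective on $M=b^mC'$. Since $h(M)$ is noetherian, some $b^n$ kills all of its $b$-power torsion. By the square-zero case, some $c^{p^e}$ lifts to a class $c'\in h(C'/b^{m+n}C')$.

Use the isomorphism $b^n:M\to b^{m+n}C'$ to regard $\delta(c')$ as an element $w\in h(M)$. The obstruction to lifting $c^{p^e}$ to $h(C')$ is the image of $b^nw$ in $h(bC')$. By exactness, $b^nw$ maps to zero in $h(C')$. Applying $b^m:C'\to M$ gives $b^{m+n}w=0$. So $w$ is torsion, $b^nw=0$, and the obstruction vanishes. ∎

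We apply this to the following data $(L,\mathfrak n,b)$.

- In Setting I, take $q\in X(k)$. Let $L=G_q$, let $\mathfrak n\subset B$ be the ideal of functions vanishing at $q$, and let $b=1$.
- In Setting II, take a subspace $\ell\subset V$ of dimension at most one, with scheme-theoretic stabilizer $N\le G_0$. Since $[x^2,x]=0$, we have $[\ell,\ell]\subset\operatorname{Lie}N$. Let $L=G_\ell$ be the subgroup with Harish-Chandra pair $(N,\ell)$, and let $\mathfrak n\subset B$ be the ideal of functions vanishing on $\ell$. If $\ell=0$, put $b=1$. Otherwise choose a homogeneous $b\in B\setminus\mathfrak n$ of positive even degree.

Let $f^*:\mathcal T\to\mathcal T(L)$ be restriction. In Setting I this means taking the fibre at $q$.

**Proposition 7.** The map $|L|\to|G;X|$ takes the locus $\{b\neq0\}$ bijectively onto $\{\mathfrak n=0,\ b\ne0\}$, both on $k$-points and on homogeneous primes. For each homogeneous prime $\mathfrak p$ in the latter locus, $\Gamma_{\mathfrak p}\mathbf 1\in\langle f_*\mathbf 1\rangle$.

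*Proof.* In Setting I, the immersion $G/G_q\to X$ of [BZ] is closed, because its image is a finite set of closed points. Let $I$ be its ideal. By faithfully flat descent, equivariant bundles on the orbit are representations of $L$. So $[A/I]=f_*\mathbf 1$ and $H(G,A/I)=H(L)$.

In Setting II, functoriality gives a map of dg algebras
$$F_G(R)\longrightarrow\operatorname{Ind}_L^GF_L(\operatorname{Sym}\ell^*)\simeq\operatorname{Ind}_L^Gk=f_*\mathbf 1.$$
Its underlying graded map is obtained by inducing $R\to\operatorname{Ind}_N^{G_0}\operatorname{Sym}\ell^*$. Let $I$ be the kernel of this last map.

For $\ell=0$ the map is onto. For a line, it is given in degree $n$ by restriction of sections of $\mathcal O(n)$ to the closed orbit $G_0/N$ in the projective space of lines in $V$. So it is onto for large $n$, and $b$ acts nilpotently on the cokernel.

In all cases, therefore, $[C/I]\to f_*\mathbf 1$ and $H(G,F(C/I))\to H(L)$ become isomorphisms after inverting $b$.

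By Lemma 3, applied to $G$ on $X$ or to $G_0$ on $V$, the ideals $\mathfrak nC\subset I$ have the same zero set. So Lemma 6 applies to the squares of homogeneous generators of $\mathfrak n$. Part (a) gives the last assertion of the proposition. Lemma 1(a) then gives surjectivity on homogeneous primes.

By part (b), every element of $H(L)[b^{-1}]$ has a $p^e$-th power in the image of $H[b^{-1}]$. This gives injectivity on primes and on points, and shows that the ring map is integral. Finally, let $\theta$ be a $k$-point in the stated locus. The kernel of the ring map lies in $\mathfrak p_\theta$, because that prime lifts. So $\theta$ lifts by lying over. ∎

## 5. Exchanging an odd square root for an even $p$-th root

Let $S$ be an ordinary finite group scheme over $k$, and let $z\in\operatorname{Lie}S$ be central in $kS$. Adjoin commuting primitive variables $v$ (odd) and $y$ (even), and put
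$$\Lambda=kS[v,y]/(v^2+y^p-z),\qquad kS^-=\Lambda/(y),\qquad kS^+=\Lambda/(v).$$
The relation is primitive, so $\Lambda$ is a noetherian cocommutative Hopf superalgebra. It is free over $kS[v]$ and over $kS[y]$. Hence $v$ and $y$ are non-zero-divisors. They are central in the underlying algebra. For $S=1$ we have $\Lambda=\mathbb P_1$.

Let $H(\Lambda)$ be the part of $\operatorname{Ext}^*_\Lambda(k,k)$ where degree and parity agree.

**Proposition 8.** (a) Inflation gives
$$H(\Lambda)=H(S^-)\oplus(\text{a square-zero ideal}),\qquad H(\Lambda)=H(S^+)[\zeta]/(\zeta^2-\chi).$$
Here $\chi$ is inflated from a generator of $H^2(\mathbb G_{a(1)},k)$ that does not depend on $S$. So the three rings have the same homogeneous spectrum, and points of $|S^-|$ with $\zeta=1$ correspond to points of $|S^+|$ with $\chi=1$. These identifications are natural in $(S,z)$ and in $k$.

(b) The category $\mathcal T(S^-)$ is stratified.

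*Proof.* Let $\mathcal C$ be the tensor category of finite-dimensional $\Lambda$-modules on which $v$ and $y$ are nilpotent. By the Artin–Rees lemma, $D^b(\mathcal C)$ embeds fully faithfully in $D(\Lambda)$. Let $\mathcal T(\Lambda)$ be its Ind-completion.

Modules over $kS^\pm$ split according to whether $z$ is nilpotent or invertible. Since $z$ is primitive, this is a decomposition as in Lemma 2. Let $\mathcal T^0(S^\pm)$ be the nilpotent part. We have inflation functors
$$\mathcal T^0(S^-)\xrightarrow{\ \alpha^*\ }\mathcal T(\Lambda)\xleftarrow{\ \beta^*\ }\mathcal T^0(S^+).$$
On compact objects their right adjoints are $\alpha_*=\operatorname{RHom}_\Lambda(\Lambda/(y),-)$ and $\beta_*=\operatorname{RHom}_\Lambda(\Lambda/(v),-)$.

(a) The two-term free resolution of $\Lambda/(y)$ shows that $\alpha_*\mathbf 1$ has cohomology $k$ in degrees $0$ and $1$, and no other cohomology. Let $\lambda\in\operatorname{Ext}^1_\Lambda(k,k)$ be the even class of $k[y]/(y^2)$. Its pullback to $\operatorname{Ext}^1_\Lambda(\Lambda/(y),k)$ is nonzero, since the augmentation of $\Lambda/(y)$ does not lift to $k[y]/(y^2)$. So the maps adjoint to $1$ and $\lambda$ give an isomorphism
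$$\mathbf 1\oplus\mathbf 1[-1]\cong\alpha_*\mathbf 1.$$

Up to a nonzero scalar, $\zeta$ is the class of $k[v]/(v^2)$. The same argument gives $\mathbf 1\oplus\Pi\mathbf 1[-1]\cong\beta_*\mathbf 1$.

Thus $\operatorname{Ext}^*_\Lambda(k,k)$ is free over $H^*(S^-,k)$ on $1,\lambda$, and free over $H^*(S^+,k)$ on $1,\zeta$. Graded commutativity gives $\lambda^2=0$, which proves the first formula.

The cohomology of $S^+$ has even parity. Hence $H(\Lambda)=H(S^+)\oplus H(S^+)\zeta$, and $\zeta^2$ equals a class $\chi\in H^2(S^+,k)$. By naturality $\chi$ is inflated from the case $S=1$. There it is nonzero, since $H^*(\mathbb G_a^-,k)=k[\zeta]$ injects into $\operatorname{Ext}^*_\Lambda(k,k)$. This proves (a), and also shows that $H(\mathbb P_1)=k[\zeta]$.

(b) Every simple object of $\mathcal C$ is killed by $v$. So the image of $\beta^*$ generates $\mathcal T(\Lambda)$, and $\beta_*$ is conservative. By (S3) and the projection formula,
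$$\operatorname{supp}\beta_*M=\operatorname{supp}M.\tag{4}$$
The two-term bimodule resolution of $\Lambda/(v)$ gives a natural fibre sequence
$$\beta^*\beta_*M\longrightarrow M\xrightarrow{\ v\ }M\otimes\Pi\mathbf 1$$
for compact $M$, and hence for all $M$ by passage to colimits. In particular $\beta^*\beta_*M\in\langle M\rangle$.

Since $S^+$ is an ordinary group scheme, $\mathcal T^0(S^+)$ is stratified by §1. If $\mathfrak p\in\operatorname{supp}M$, then (4) gives $\Gamma_{\mathfrak p}\mathbf 1\in\langle\beta_*M\rangle$. Applying $\beta^*$ and (S3) gives $\Gamma_{\mathfrak p}\mathbf 1\in\langle M\rangle$ in $\mathcal T(\Lambda)$. So $\mathcal T(\Lambda)$ is stratified.

The functor $\alpha^*$ is bijective on homogeneous spectra, and $\mathbf 1$ is a summand of $\alpha_*\mathbf 1$. By Lemma 1, $\mathcal T^0(S^-)$ is stratified. By Lemma 2, so is $\mathcal T(S^-)$. ∎

For $(S,z)=(S_x,x^2)$ we have $S^\pm=G_x^\pm$.

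## 6. Proofs of Theorems A and B

We first compare the stabilizer of a vector with that of its line. Let $k=\bar k$, let $0\ne x\in V$, and put $\ell=kx$. Then $G_x^-$ has Harish-Chandra pair $(S_x,\ell)$. It is normal in $G_\ell$, with diagonalizable quotient $D=N/S_x\subset\mathbb G_m$. This has three consequences.

- The trivial module is a summand of $\operatorname{Ind}_{G_x^-}^{G_\ell}k=\mathcal O(D)$.
- We have $H(G_\ell)=H(G_x^-)^D$. So $|G_x^-|\to|G_\ell|$ is onto, and its fibres are the $D(k)$-orbits, both on $k$-points and on homogeneous primes.
- The group $D(k)\subset k^\times$ acts through conjugation by elements of $N(k)$, and scales $\zeta$ by the inverse of its character on $\ell$.

**Proof of Theorem A.** Finite generation is Lemma 3. By Lemma 4, it suffices to prove minimality at a rational prime $\mathfrak p$ when $k=\bar k$.

First let $X$ be a point. The contraction $\mathfrak n$ of $\mathfrak p$ along (2) is again rational. Since $R$ is finite over $R^{G_0}$, it is the ideal of invariants vanishing on some subspace $\ell$ of dimension at most one.

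The category $\mathcal T(G_\ell)$ is stratified. For $\ell=0$ we have $G_\ell=G_0$, and this was noted in §1. For $\ell=kx$ it follows from Proposition 8(b), Lemma 1 and the three facts above.

By Proposition 7, exactly one prime of $H(G_\ell)$ lies over $\mathfrak p$, and $\Gamma_{\mathfrak p}\mathbf 1\in\langle f_*\mathbf 1\rangle$. Lemma 1 gives minimality at $\mathfrak p$. Thus $\mathcal T(G)$ is stratified for every $G$ over every field.

Now let $X$ be arbitrary. The prime $\mathfrak p$ contracts to a maximal ideal of $(A^G)_{\bar0}$, which is the ideal of some $q\in X(k)$. We have just shown that $\mathcal T(G_q)$ is stratified. Proposition 7 and Lemma 1 again give minimality at $\mathfrak p$.

Assertions 1–3 are the standard consequences of stratification when graded morphisms between compact objects are finitely generated [BIK2, §§4, 6, 7]. The identification of the Balmer spectrum then follows from [B, Theorem 5.2]. ∎

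**Proof of Theorem B.** The first bijection follows from Lemma 3 and Proposition 7 in Setting I.

The map (2) gives $|G|(k)\to V/G(k)$, and we compute its fibres. By Proposition 7, the fibre over $0$ is $|G_0|(k)$. For $x=0$ we have $G_x^-=G_0\times\mathbb G_a^-$ and $H(G_x^-)=H(G_0)[\zeta]$, so this fibre is the stated set.

Let $x\ne0$. By naturality of (2), a point $\theta$ of $|G_x^-|$ lies over the orbit of $\theta(\zeta)x$. This is the orbit of $x$ exactly when $\theta(\zeta)\in D(k)$. By Proposition 7 and the facts above, the fibre in $|G|(k)$ is the set of $D(k)$-orbits of such points $\theta$. Each of these orbits contains exactly one point with $\theta(\zeta)=1$.

The last assertion is Proposition 8(a). ∎

## 7. Proofs of Theorems C and D

Let $k=\bar k$, and let $(S,z)$ be as in §5. For a homomorphism $\psi:\mathbb G_{a(r)}\to S^+$, consider the composite with $S^+\to S^+/S=\mathbb G_{a(1)}$. It kills $u_0,\dots,u_{r-2}$ and sends $u_{r-1}$ to $cy$ for some $c\in k$. Call $\psi$ *normalized* if $c=1$.

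Use $\chi$ as the generator in (K4). Then the value of $\chi$ at the point given by $\psi$ is $c^p$.

**Lemma 9.** Hopf maps $\phi:\mathbb P_r\to kS^-$ with $\phi(v)=v$ correspond bijectively to normalized homomorphisms $\phi^+:\mathbb G_{a(r)}\to S^+$, by
$$\phi^+(u_i)=\phi(u_i)\quad(i<r-1),\qquad\phi^+(u_{r-1})=\phi(u_{r-1})+y.$$
The point $\Psi(\phi)$ has $\zeta=1$, and corresponds under Proposition 8(a) to the point given by $\phi^+$.

*Proof.* The elements $\phi(u_i)$ are even, so they lie in $kS$. Since $y$ is central and $y^p=z$ in $kS^+$, the relation $\phi(u_{r-1})^p=-z$ is equivalent to $\phi^+(u_{r-1})^p=0$. Adding a primitive element to the image of $u_{r-1}$ preserves its coproduct formula. So $\phi^+$ is a normalized homomorphism.

Conversely, given a normalized $\phi^+$, the same formulas define a Hopf map from the even part of $\mathbb P_r$ to $kS^+$. Its composite with $kS^+\to k\mathbb G_{a(1)}$ is trivial, so its image lies in $kS$. It extends to $\mathbb P_r\to kS^-$ by $v\mapsto v$.

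Define a map of augmented superalgebras
$$j:\mathbb P_1\to\Lambda,\qquad u\mapsto\phi(u_{r-1})+y,\quad v\mapsto v.$$
It is well defined because $-z+y^p+v^2=0$. Pulling back along $j$ and setting $\zeta=1$ gives a point of $\operatorname{Spec}H(\Lambda)$ at which $\zeta=1$.

Modulo $y$, the map $j$ is $\phi_1$. Modulo $v$, it induces the map $k[u]/(u^p)\to kS^+$ attached to $\phi^+$. So this point restricts to the two points in the statement. ∎

**Proof of Theorem C.** We show that every homogeneous prime $\mathfrak p$ of $H(G)$ comes from an elementary subgroup over an extension field.

Choose an algebraically closed $K$ and a $K$-point of $|G|$ with kernel $\mathfrak p$. By Theorem B, $\mathfrak p$ comes from a prime of $H(G_x^-)$ not containing $\zeta$, for some $x\in V\otimes K$. Consider the corresponding prime of $H(G_x^+)$. By (K3), after enlarging $K$ it comes from a subgroup
$$E'=\mathbb G_{a(r)}\times(\mathbb Z/p)^s\le G_x^+.$$

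The prime does not contain $\chi$, so $E'\to\mathbb G_{a(1)}$ is nontrivial. The factor $(\mathbb Z/p)^s$ maps trivially, so it lies in $S_x$. After rescaling, the embedding of $\mathbb G_{a(r)}$ is normalized. Lemma 9 gives a Hopf map
$$\mathbb P_r\otimes K(\mathbb Z/p)^s\longrightarrow KG_x^-.$$
Its image is $KS_1^-$, for a subgroup $S_1\le S_x$ with $x^2\in\operatorname{Lie}S_1$, and $E'\le S_1^+$. By the naturality in Proposition 8(a), $\mathfrak p$ comes from $S_1^-$. Hence it comes from the image of $S_1^-$ in $G_K$, which is elementary.

By Theorem A and (1), the restrictions to elementary subgroups are now jointly conservative on $\mathcal T(G)$. A lift of a nonmaximal prime is nonmaximal, so they are jointly conservative on $\operatorname{StMod}kG$ too. This proves the statement on projectivity.

Finally, regard $U$ as a ring object of $\mathcal T(G)$. A homogeneous class is nilpotent if and only if the mapping telescope of multiplication by it on $U$ is zero. Restriction and field extension preserve this telescope, so joint conservativity finishes the proof. ∎

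**Proof of Theorem D.** We first work over an algebraically closed field.

*Bijectivity.* Let $\phi\in V_r(G)(k)$ and put $x=\phi(v)$. The even part of $\mathbb P_r$ maps onto a purely even Hopf subalgebra commuting with $x$, so it maps into $kS_x$. Thus the maps $\phi$ with $\phi(v)=x$ are the same as the Hopf maps $\mathbb P_r\to kG_x^-$ fixing $v$.

The group $G_x^+$ is generated by $S_x$ and a central subgroup of height one, so it has height $\le r$. By Lemma 9 and (K4), $\Psi$ identifies these maps with the points of $|G_x^-|$ at which $\zeta=1$. Since $G(k)$ is trivial, Theorem B shows that $\Psi$ is bijective on $k$-points.

*Supports.* By (1), we may replace $G$ by $S^-=G_x^-$ and assume $\phi(v)=v$. We treat separately the summands of $M$ on which $z$ is invertible and nilpotent.

Suppose $z$ is invertible on $M$. The map
$$M\otimes k[v]/(v^2)\cong kS^-\otimes_{kS}M\longrightarrow M$$
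is split by $m\mapsto\frac12(1\otimes m+v\otimes v^{-1}m)$. So $\zeta$ acts as zero on $M$, and $\Psi(\phi)$ is not in its support. Also $\phi_1^*M$ is supported on the smooth locus $v\ne0$ of the curve $\operatorname{Spec}\mathbb P_1$, so it has finite projective dimension.

Suppose $z$ is nilpotent on $M$, and put $M'=\alpha^*M$. By (1), (4) and Lemma 9, $\Psi(\phi)$ lies in the support of $M$ exactly when the point of $\phi^+$ lies in the support of $\beta_*M'$. A bounded complex agrees with a module modulo perfect complexes. So by (K4), this holds exactly when $\beta_*M'$ is not perfect over $k[u]/(u^p)=\mathbb P_1/(v)$.

Since $v$ is a non-zero-divisor in both rings, $\Lambda/(v)=\Lambda\otimes^{\mathbf L}_{\mathbb P_1}\mathbb P_1/(v)$. Also $j^*M'=\phi_1^*M$. By adjunction,
$$\operatorname{RHom}_{\mathbb P_1/(v)}(k,\beta_*M')\cong\operatorname{RHom}_{\mathbb P_1}(k,\phi_1^*M).$$
The left side is bounded exactly when $\beta_*M'$ is perfect over $\mathbb P_1/(v)$. The module $\phi_1^*M$ has finite length and is supported at the origin. So the right side is bounded exactly when this module has finite injective dimension. Since $\mathbb P_1$ is Gorenstein, that is equivalent to finite projective dimension. This proves the support criterion, and (1) transfers it to geometric points over an arbitrary base field.

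*Homeomorphism.* Now let $k$ be arbitrary. Give $u_i$ weight $2p^i$ and $v$ weight $p^r$. Then $k[V_r(G)]$ is a finitely generated connected graded algebra, and $\Psi^*$ multiplies degrees by $p^r$ [DK2]. We have shown that $\Psi$ is bijective on geometric points. Its fibre over the vertex is therefore finite, so $\Psi$ is finite by the graded Nakayama lemma. A finite morphism that is bijective on geometric points is a universal homeomorphism. ∎
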